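\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{fullpage}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{construction}[equation]{Construction}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\ini}{\operatorname{in}}

\title{Betti diagrams over complete intersections and lex-plus-powers ideals in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

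\begin{document}

\begin{abstract}
We compare an arbitrary graded complete intersection with the one defined by powers of the variables. Up to scalar multiple, the two rings have the same Betti diagrams. When the defining forms have equal degree, we remove the scalar by a change of coordinates with coefficients in a division ring. This proves the lex-plus-powers conjecture over every field for regular sequences of forms of one degree. In particular, the Eisenbud--Green--Harris conjecture on quadrics and its Cayley--Bacharach consequence hold in every characteristic. We also prove the Eisenbud--Green--Harris conjecture over every field for all regular sequences of length three.
\end{abstract}

\maketitle

\section{Introduction}

Let $S=\Bbbk[x_1,\dots,x_n]$ be a standard graded polynomial ring over a field. Boij--S\"oderberg theory classifies the Betti diagrams of graded $S$-modules up to scalar multiple~\cite{ES09}. Berkesch, Erman, Kummini, and Sam showed that the partial order on the extremal rays of the resulting cone is detected by homomorphisms, and they proposed this as a way to carry the theory to other graded rings~\cite{BEKS}. We study the rings $R=S/(f_1,\dots,f_c)$, where $f_1,\dots,f_c$ is a regular sequence of forms of degrees $2\le e_1\le\dots\le e_c$. We call $(n;e_1,\dots,e_c)$ the \emph{type} of $R$.

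Our first result says that, up to scalar multiple, only the type matters. Our second and main result is a comparison in which no scalar appears. A \emph{lex-plus-powers ideal} is the sum of $(x_1^{e_1},\dots,x_c^{e_c})$ and a lex ideal.

\begin{thm}\label{thm:cone}
Complete intersections over $\Bbbk$ of the same type have the same cone of Betti diagrams. The relation on the rays of this cone defined by homomorphisms between Cohen--Macaulay modules also depends only on the type.
\end{thm}

\begin{thm}\label{thm:lpp}
Let $\Bbbk$ be any field, and suppose that $e_2=\dots=e_c$. For every homogeneous ideal $I\supseteq(f_1,\dots,f_c)$, there is a lex-plus-powers ideal $L$ with the same Hilbert function as $I$, and
\[
\beta_{i,j}(S/I)\le\beta_{i,j}(S/L)\qquad\text{for all }i,j.
\]
\end{thm}

For arbitrary degrees, the existence of $L$ is the Eisenbud--Green--Harris conjecture, first posed for quadrics~\cite{EGH93,EGH96}. The inequality is the lex-plus-powers conjecture of Charalambous and Evans; see~\cite{FR}.

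Theorem~\ref{thm:cone} is elementary, and an example shows why Theorem~\ref{thm:lpp} needs more. Let $f_1,f_2,f_3$ be general quadrics in three variables. Their span contains no square, so in no coordinate system does the initial ideal contain the square of the smallest variable. One can instead choose commuting $w\times w$ matrices of linear forms whose squares are the $f_a$. This turns $S/I$ into a module with $w$ generators over $R'=\Bbbk[y_1,y_2,y_3]/(y_1^2,y_2^2,y_3^2)$, and it is how we prove Theorem~\ref{thm:cone}. But the nonlinear restrictions on Hilbert functions are lost. The module $R'/(y_1,y_2,y_3)^3\oplus\Bbbk^2$ has Hilbert function $3\cdot(1,1,1)$, while no quotient of $R'$ has Hilbert function $(1,1,1)$.

The remedy is to replace the matrix algebra by a division ring, over which the new module is again cyclic. Most of this paper is devoted to constructing that ring.

\begin{thm}\label{thm:division}
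Let $\Bbbk$ be algebraically closed, and let $F_1,\dots,F_n\in S$ be a regular sequence of forms of degree $e\ge2$. There are a division $\Bbbk$-algebra $D$, commuting linear forms $X_1,\dots,X_n\in D\otimes_\Bbbk S_1$, and central elements $\lambda_{ab}\in D$, algebraically independent over $\Bbbk$, such that
\[
X_a^e=\sum_{b=1}^n\lambda_{ab}F_b\qquad\text{for }a=1,\dots,n.
\]
\end{thm}

We write down a graded algebra in which such an equation holds, and the difficulty is to show that it has no zero divisors. The key fact is that a symmetric multilinear form is irreducible unless it is a multiple of evaluation at a point. Since the $F_b$ have no common zero, a certain locus therefore has codimension two rather than one. This forces a divisibility in Hilbert series that leaves no room for a zero divisor. The argument is the same in all characteristics, including those dividing $e$.

Theorem~\ref{thm:division} has two further consequences. For Hilbert functions, a second degree may be arbitrary.

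\begin{thm}\label{thm:egh}
Let $\Bbbk$ be any field, and suppose that $e_3=\dots=e_c$. Every homogeneous ideal containing $f_1,\dots,f_c$ has the Hilbert function of a lex-plus-powers ideal. In particular, this holds whenever $c\le3$.
\end{thm}

We also obtain the Cayley--Bacharach bound conjectured in~\cite{EGH93,EGH96}, for equal degrees.

\begin{cor}\label{cor:cb}
Let $\Omega\subset\PP^c_\Bbbk$ be a zero-dimensional complete intersection of hypersurfaces of degree $e\ge2$. A hypersurface of degree $d$ that does not contain $\Omega$ meets it in a scheme of degree at most
\[
e^c-\min\Big\{\prod_{i=1}^c(e-\alpha_i)\ \Big|\ \alpha_i\in\{0,\dots,e-1\},\ \sum_i\alpha_i\le d\Big\}.
\]
For quadrics and $d\le c$, this bound is $2^c-2^{c-d}$.
\end{cor}

For pure powers, the two conjectures are theorems of Clements--Lindstr\"om~\cite{CL} and Mermin--Murai~\cite{MM}, and we reduce to those results. Other known cases of the Hilbert function statement include rapidly increasing degrees~\cite{CM}, products of linear forms~\cite{Ab}, and five quadrics~\cite{GH}. The Betti number statement is known for rapidly increasing degrees in characteristic zero~\cite{CS}.

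We also recall preprints of OpenAI~\cite{OAI} announcing both conjectures in characteristic zero, for arbitrary degrees, by means of commuting linear forms over a division algebra. We have not been able to consult them, and we use none of their results. The idea of reducing to such forms should nevertheless be credited to them, and we claim Theorems~\ref{thm:lpp} and~\ref{thm:egh} as new only in positive characteristic. We do not settle the conjectures for arbitrary degrees.

\subsection*{Outline}
In Section~\ref{sec:cone}, we transport Betti diagrams along roots of forms and prove Theorem~\ref{thm:cone}. Section~\ref{sec:roots} constructs the graded algebra mentioned above. We establish the divisibility of Hilbert series in Section~\ref{sec:hilbert} and deduce Theorem~\ref{thm:division} in Section~\ref{sec:division}. Section~\ref{sec:lpp} contains the proofs of Theorems~\ref{thm:lpp} and~\ref{thm:egh} and of Corollary~\ref{cor:cb}. Section~\ref{sec:remarks} discusses other degrees.

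\section{The cone of Betti diagrams over a complete intersection}\label{sec:cone}

Tensor products are over $\Bbbk$ unless marked otherwise. The \emph{cone of Betti diagrams} of $R$ is spanned by the diagrams $\beta^R(M)$ of the finitely generated graded $R$-modules. Extending the definition in~\cite[\S8]{BEKS}, we write $\rho\preceq\rho'$ for two rays if there are Cohen--Macaulay modules $M$ and $M'$, with diagrams on $\rho$ and $\rho'$, such that $\Hom_R(M',M)_{\le0}\ne0$.

For a division $\Bbbk$-algebra $D$, let $D[y]$ be the polynomial ring in central variables $y_1,\dots,y_n$. Modules over $D[y]$ are right modules, and their Hilbert functions and Betti numbers are dimensions over $D$. Since nonzero leading coefficients are invertible, initial submodules behave as they do over a field.

\begin{lemma}\label{lem:transport}
Let $W$ be a right $D$-vector space of dimension $w$, and let $B=W\otimes S$. Let $K\supseteq\Bbbk$ be a central subfield of $D$, and let $Q_1,\dots,Q_n$ be a regular sequence of forms in $K\otimes S$. Suppose that $X_1,\dots,X_n$ are commuting $D\otimes S$-linear endomorphisms of $B$ of degree one, with $X_a^{\deg Q_a}=Q_a$. Let $y_a$ act on $B$ as $X_a$. Then $B$ is a free $D[y]$-module with $w$ generators in degree zero, and
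\[
\beta^{D[y]}(B\otimes_SM)=w\cdot\beta^S(M)
\]
for every finitely generated graded $S$-module $M$.
\end{lemma}

\begin{proof}
The module $B$ is free over $K\otimes S$, so the powers $y_a^{\deg Q_a}$ form a $B$-regular sequence. Regular sequences of forms on a graded module that is bounded below may be permuted, and a power in the last position may be replaced by its root. Thus $y_1,\dots,y_n$ is $B$-regular, and $B$ is free over $D[y]$. Its Hilbert series is $w/(1-t)^n$, so it has $w$ generators, all of degree zero.

Let $G_\bullet$ be the minimal free resolution of $M$. Since $B$ is flat over $S$, the complex $B\otimes_SG_\bullet$ is a free resolution of $B\otimes_SM$ over $D[y]$. It is minimal because $S_{>0}B=B_{>0}=B\cdot(y_1,\dots,y_n)$.
\end{proof}

Let $\zeta\in\overline\Bbbk$ be a root of the $e$th cyclotomic polynomial. This polynomial divides $q^e-1$ and the Gaussian binomial coefficients $\binom ej_q$ for $0<j<e$. So in any characteristic $\zeta^e=1$, and
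\begin{equation}\label{eq:qbinom}
(U_1+\dots+U_m)^e=U_1^e+\dots+U_m^e\quad\text{if }U_iU_{i'}=\zeta U_{i'}U_i\text{ for all }i'<i.
\end{equation}

The next proof uses the matrices of Backelin and Herzog~\cite{BH}, combined as in~\cite{HUB}. The use of Ulrich modules to compare cones goes back to Eisenbud and Schreyer~\cite{ES11}.

\begin{proof}[Proof of Theorem~\ref{thm:cone}]
Write a form of degree $e$ as $f=\sum_{i=1}^m\prod_{j\in\ZZ/e}v_{ij}$ with $v_{ij}$ linear. Consider the $m$th tensor power over $\Bbbk(\zeta)$ of a space with basis $\{b_j\}_{j\in\ZZ/e}$. On the $i$th factor, put $T_ib_j=v_{ij}b_{j+1}$ and $\Omega_ib_j=\zeta^jb_j$. By~\eqref{eq:qbinom}, the operator $\sum_i\Omega_1\cdots\Omega_{i-1}T_i$ has $e$th power $f$. We regard it as a matrix of linear forms over $\Bbbk$.

Extend $f_1,\dots,f_c$ to a regular sequence $f_1,\dots,f_n$. Choose such a matrix $X_a$ for each $f_a$, and let these matrices act on separate factors of a tensor product $W$. Lemma~\ref{lem:transport} applies with $D=\Bbbk$. Put $R'=\Bbbk[y]/(y_1^{e_1},\dots,y_c^{e_c})$. Then
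\[
\overline B=B/(f_1,\dots,f_c)B=B/(y_1^{e_1},\dots,y_c^{e_c})B
\]
is free over both $R$ and $R'$, with $w$ generators in degree zero.

As in the lemma, $\overline B\otimes_R-$ takes minimal free resolutions over $R$ to minimal free resolutions over $R'$, and it multiplies Betti diagrams by $w$. It also multiplies Betti diagrams over the polynomial ring by $w$, so it preserves the Cohen--Macaulay property. It is faithful, so it preserves nonzero homomorphisms. The functor $\overline B\otimes_{R'}-$ has the same properties. Hence $R$ and $R'$ have the same cone and the same relation $\preceq$.
\end{proof}

\section{Construction of roots of forms}\label{sec:roots}

In Sections~\ref{sec:roots}--\ref{sec:division}, we use the hypotheses of Theorem~\ref{thm:division}. We assume that $n\ge2$, since for $n=1$ one may take $D=\Bbbk(u)$ and $X_1=ux_1$. We let the linear forms $v_{ij}$ of the previous proof vary, and we absorb the cyclic shifts into the multiplication by means of a Zhang twist~\cite{Zh}.

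\begin{construction}\label{con:A}
Let $\fa\subset S_e$ be the span of $F_1,\dots,F_n$. Put $\Phi=(S_e/\fa)^*$ and $r=\dim\Phi\ge1$. Fix an integer
\[
m\ge\max\{r+4e^2r^2,\ \dim S_{e-1}\}.
\]
Let $\cO$ be the polynomial ring in the $N=mne$ variables $z_{ijl}$, where $1\le i\le m$, $j\in\ZZ/e$, and $1\le l\le n$. We call $i$ the \emph{block} and $j$ the \emph{slot} of $z_{ijl}$. Set
\[
v_{ij}=\sum_lz_{ijl}x_l,\qquad Q=\sum_{i=1}^m\prod_{j\in\ZZ/e}v_{ij}\in\cO\otimes S_e,\qquad g_\varphi=\varphi(Q)\in\cO\quad(\varphi\in\Phi).
\]
Let $C=\cO/(g_\varphi\mid\varphi\in\Phi)$. In $C\otimes S_e$ we have $Q=\sum_b\lambda_bF_b$ for unique $\lambda_b\in C$.

Let $\Gamma$ be the abelian group generated by $\varepsilon_1,\dots,\varepsilon_m$ subject to $e\varepsilon_1=\dots=e\varepsilon_m$. Give $z_{ijl}$ degree $\varepsilon_i$. Then $C$ is $\Gamma$-graded, and $g_\varphi$ and $\lambda_b$ have degree $e\varepsilon_1$. The total degree $\gamma\mapsto|\gamma|$, defined by $|\varepsilon_i|=1$, has fibers of size $e^{m-1}$.

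Define automorphisms $\theta_1,\dots,\theta_m$ of $\cO$ by
\[
\theta_i(z_{i'jl})=
\begin{cases}
\zeta z_{i'jl}&\text{if }i'<i,\\
z_{i,j+1,l}&\text{if }i'=i,\\
z_{i'jl}&\text{if }i'>i.
\end{cases}
\]
They commute, preserve degrees, fix $Q$, and satisfy $\theta_i^e=1$. They therefore give an action $\gamma\mapsto\theta^\gamma$ of $\Gamma$ on $C$, which factors through a finite group. Let $A$ be the graded vector space $C$ with the associative product
\[
a*b=a\,\theta^\gamma(b)\qquad\text{for }a\in C_\gamma.
\]
Finally, put $X=v_{10}+\dots+v_{m0}\in A\otimes S_1$.
\end{construction}

\begin{prop}\label{prop:A}
In $A\otimes S$ we have $X^e=\sum_b\lambda_bF_b$. The $\lambda_b$ are central in $A$ and algebraically independent over $\Bbbk$. For every division $\Bbbk$-algebra $D$, the ring $D\otimes A$ is noetherian.
\end{prop}

\begin{proof}
The $e$th power of $v_{i0}$ in $A\otimes S$ is $\prod_jv_{ij}$, and $v_{i0}*v_{i'0}=\zeta\,v_{i'0}*v_{i0}$ for $i'<i$. So $X^e=Q$ by~\eqref{eq:qbinom}.

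A $\theta$-invariant element of $C$ whose degree is a multiple of $e\varepsilon_1$ is central in $A$, and multiplication by it is the same in $A$ as in $C$. The $\lambda_b$ are such elements. Since $m\ge\dim S_{e-1}$, every element of $\fa$ is a sum of $m$ products of linear forms. Thus $(\lambda_b)\colon\operatorname{Spec}C\to\fa$ is surjective, and the $\lambda_b$ are algebraically independent.

Each $z_{ijl}^e$ is a root of the monic polynomial whose roots form its $\theta$-orbit. The coefficients of these polynomials generate a finitely generated central subalgebra $C_0$, over which $A$ is a finite module. So $D\otimes A$ is finite on either side over the noetherian ring $D\otimes C_0$.
\end{proof}

\begin{thm}\label{thm:domain}
For every division $\Bbbk$-algebra $D$, the ring $D\otimes A$ is a domain.
\end{thm}

The proof is given in Section~\ref{sec:division} and has two steps.
\begin{enumerate}
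\item[(i)] Constrain the $\Gamma$-graded Hilbert series of modules over $D\otimes C$.
\item[(ii)] Deduce that the multiplicity of each graded $D\otimes A$-module is an integer multiple of that of $D\otimes A$ itself.
\end{enumerate}
Passing from (ii) to the absence of zero divisors is a familiar argument for regular algebras; compare~\cite{ATV}.

\section{Divisibility of Hilbert series}\label{sec:hilbert}

In the group ring $\ZZ[\Gamma]$, write $t^\gamma$ for the element $\gamma$, and put $t_i=t^{\varepsilon_i}$ and $\tau=t_1^e=\dots=t_m^e$. A finitely generated $\Gamma$-graded $D\otimes\cO$-module $M$ has a Hilbert series $H_M$ and a numerator
\[
K(M)=H_M\cdot\prod_i(1-t_i)^{ne}\in\ZZ[\Gamma].
\]
Let $\fB\subset\ZZ[\Gamma]$ be the ideal generated by the products $\prod_{i\in U}(1-t_i)^2$, where $U$ runs over the subsets of $\{1,\dots,m\}$ of size $m-r+1$. The following proposition is step~(i).

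\begin{prop}\label{prop:K}
The $g_\varphi$, for $\varphi$ in a basis of $\Phi$, form a regular sequence. For every finitely generated $\Gamma$-graded $D\otimes C$-module $M$, we have
\[
K(M)\in\big((1-\tau)^r\big)+\fB.
\]
\end{prop}

Let $\cO'\subset\cO$ be generated by the variables in nonzero slots. It is the coordinate ring of $Y=(V^{e-1})^m$, where $V=S_1$. The $g_\varphi$ are linear forms in the variables of slot $0$, with coefficients in $\cO'$. Let $Z\subset Y$ be the locus where their $r\times mn$ coefficient matrix has rank less than $r$. Then $Z=\bigcup_{\varphi\ne0}Z_\varphi^m$, where
\[
Z_\varphi=\{(v_1,\dots,v_{e-1})\in V^{e-1}\mid\varphi(v_0v_1\cdots v_{e-1})=0\text{ for all }v_0\in V\}.
\]

\begin{lemma}\label{lem:codim}
For $0\ne\varphi\in\Phi$, the locus $Z_\varphi$ has codimension at least two. For $U\subseteq\{1,\dots,m\}$, the projection of $Z$ to the blocks in $U$ has codimension at least $2|U|-r+1$.
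\end{lemma}

\begin{proof}
Consider the nonzero symmetric multilinear form $\varphi(v_0\cdots v_{e-1})$ on $V^e$. Its irreducible factors are multilinear in disjoint sets of slots, and these sets form a partition of the slots. By unique factorization, the partition is invariant under the symmetric group. So it has either one part or $e$ parts.

In the second case, symmetry shows that the $e$ linear factors are proportional. Then $\varphi$ is a nonzero multiple of evaluation at a point of $\PP^{n-1}$. Since $\varphi(\fa)=0$, this point is a common zero of the $F_b$, which is impossible. Hence the form is irreducible.

If $Z_\varphi$ contained a hypersurface, the equation of that hypersurface would be a factor of the form not involving $v_0$. This proves the first claim. The second follows because the projection of $Z$ is the union of the sets $Z_\varphi^U$ over the $(r-1)$-dimensional space $\PP(\Phi)$.
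\end{proof}

For a module $M$ over $D\otimes\cO'$, put $K'(M)=H_M\cdot\prod_i(1-t_i)^{n(e-1)}$.

\begin{lemma}\label{lem:support}
If $M$ is a finitely generated $\Gamma$-graded $D\otimes\cO'$-module supported on $Z$, then $K'(M)\in\fB$.
\end{lemma}

\begin{proof}
A power $\fb$ of the ideal of $Z$ annihilates $M$. Present $M$ as a quotient of a free module and pass to an initial submodule. This preserves $H_M$ and gives a direct sum of shifted modules $D\otimes\cO'/J$, where each $J$ is a monomial ideal containing $\ini(\fb)$. By taking prime filtrations, we may assume that $M=D\otimes\cO'/\fp$, with $\fp\supseteq\ini(\fb)$ generated by variables. If $\fp$ contains $a_i$ variables from block $i$, then $K'(M)=\prod_i(1-t_i)^{a_i}$.

Let $U=\{i\mid a_i\le1\}$, and let $\cO'_U$ be the subring on the blocks in $U$. By Lemma~\ref{lem:codim}, the ideal $\fb\cap\cO'_U$ has height at least $2|U|-r+1$. Its initial ideal has the same height and lies in $\fp\cap\cO'_U$. Therefore
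\[
|U|\ge\sum_{i\in U}a_i\ge2|U|-r+1.
\]
So $|U|\le r-1$, and $K'(M)\in\fB$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:K}]
Over $Y\setminus Z$, the equations $g_\varphi$ have codimension $r$. The locus $Z$ has codimension at least $2m-r+1\ge r$. This proves the first claim.

Let $H=\bigoplus_qH_q$ be the Koszul homology of $M$ with respect to the variables of slot $0$. It is finitely generated over $D\otimes\cO'$. For a module with such a homological grading, write $[H]=\sum_q(-1)^qK'(H_q)$. Then $K(M)=[H]$.

Write $g_\varphi=\sum a_{il}z_{i0l}$ with $a_{il}\in\cO'$. Put $\omega_\varphi=\sum a_{il}\epsilon_{il}$, where $\epsilon_{il}$ is the Koszul generator mapping to $z_{i0l}$. Since $\partial\omega_\varphi=g_\varphi$ annihilates $M$, multiplication by the $\omega_\varphi$ makes $H$ a module over the exterior algebra $\Lambda$ on $\Phi$. The generators of $\Lambda$ have homological degree one and $\Gamma$-degree $e\varepsilon_1$. Filtering $H$ by the powers of the augmentation ideal $\Lambda^+$ gives a surjection
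\[
\pi\colon\Lambda\otimes(H/\Lambda^+H)\longrightarrow\operatorname{gr}H.
\]

Localize at a prime of $\cO'$ outside $Z$. The $\omega_\varphi$, for $\varphi$ in a basis of $\Phi$, are then part of a basis of the span of the $\epsilon_{il}$. The localized Koszul complex is therefore the tensor product of $\Lambda$, with zero differential, and the Koszul complex on the remaining basis elements. So $\pi$ is an isomorphism at this prime. Thus $\ker\pi$ is supported on $Z$, and
\[
K(M)=(1-\tau)^r\,[H/\Lambda^+H]-[\ker\pi].
\]
Lemma~\ref{lem:support} completes the proof.
\end{proof}

For step~(ii), we apply this to Hilbert functions that depend only on the total degree. Define an additive map
\[
\Delta\colon\ZZ[t^{\pm1}]\to\ZZ[\Gamma],\qquad\Delta(t^d)=\sum_{|\gamma|=d}t^\gamma.
\]
Note that $\Delta(tP)=t_i\Delta(P)$ for every $i$.

\begin{lemma}\label{lem:arith}
If $P\in\ZZ[t^{\pm1}]$ and $\Delta(P)\in((1-\tau)^r)+\fB$, then $P/(1-t^e)^r$ has no pole at $t=1$, and its value there is an integer.
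\end{lemma}

The smallest case shows why the squares in the definition of $\fB$ matter.

\begin{example}
Let $n=e=2$ and $\fa=\langle x_1^2,x_2^2\rangle$, so that $r=1$. Modulo $1-\tau$ we have $(1-t_i)^2=2(1-t_i)$. Hence all coefficients of $\Delta(P)$ in $\ZZ[(\ZZ/2)^m]$ are divisible by $2^m$. These coefficients are the sum of the coefficients of $P$ in even degrees and the corresponding sum in odd degrees. So $4$ divides $P(-1)$.

Setting all $t_i=1$ shows that $P=(1-t)P_1$. Then $P_1(1)\equiv P_1(-1)\equiv0\pmod2$, as the lemma claims. With $1-t_i$ in place of $(1-t_i)^2$, the factor $2^m$ would be absent.
\end{example}

\begin{proof}[Proof of Lemma~\ref{lem:arith}]
Setting all $t_i=t$ shows that $e^{m-1}P$ lies in the ideal generated by $(1-t^e)^r$ and $(1-t)^{2(m-r+1)}$. Thus $P=(1-t)^rP_1$ with $P_1\in\ZZ[t^{\pm1}]$. We must show that $e^r$ divides $P_1(1)$.

Put $E=\ZZ[t^{\pm1}]$ and $E_0=\ZZ[\tau^{\pm1}]\subset E$, where $\tau=t^e$. Put $u=1-\tau$ and $s=1+t+\dots+t^{e-1}$, so that $u=(1-t)s$. A subscript $\QQ$ denotes rational coefficients. The ring $\ZZ[\Gamma]$ is the $m$th tensor power of $E$ over $E_0$.

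Let $\eta\colon E\to E_0$ keep the terms whose exponent is divisible by $e$. For $\mu_1,\dots,\mu_m\in E_\QQ$, define an $E_0$-linear map
\[
\eta_\mu\colon\ZZ[\Gamma]\to E_{0,\QQ},\qquad h_1\otimes\dots\otimes h_m\longmapsto\prod_i\eta(\mu_ih_i).
\]
Then
\begin{equation}\label{eq:eta}
\eta_\mu(\Delta(P))=\eta(P\mu_1\cdots\mu_m).
\end{equation}
Indeed, it suffices to check this for $P=t^d$ and $\mu_i=t^{a_i}$. If $e$ divides $d+\sum a_i$, there is exactly one $\gamma\in\Gamma$ with $|\gamma|=d$ and $\gamma_i\equiv-a_i\pmod e$ for all $i$. Otherwise there is none.

Now let
\[
\nu=\frac{1-s/e}{1-t}\in\frac1eE,\qquad\text{so that}\qquad(1-t)^2\nu=(1-t)-\frac ue.
\]
Take $\mu_1=t^j\nu$ for some $j\in\ZZ$, and $\mu_2=\dots=\mu_m=\nu$. Apply $\eta_\mu$ to a generator of $\fB$ times a monomial. The result is a product of $m-r+1$ factors in $E_0+(u/e)E_0$ and $r-1$ factors in $(1/e)E_0$. Modulo $u^r$, at most $r-1$ factors of the first kind can contribute a denominator. By~\eqref{eq:eta} and the hypothesis,
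\[
e^{2r}\eta(t^jP\nu^m)\in E_0+u^rE_{0,\QQ}.
\]
This holds for all $j$, so $e^{2r}P\nu^m\in E+u^rE_\QQ$. Multiplying by $(1-t)^m$ gives
\[
e^{2r}P\,(1-s/e)^m\in(1-t)^mE+s^rE_\QQ.
\]
Modulo $s^r$, the inverse of $(1-s/e)^m$ is $\sum_{j<r}\binom{m+j-1}j(s/e)^j$, which lies in $e^{-r}E$. Since $E/(s^r)$ is torsion free, we conclude that
\begin{equation}\label{eq:deep}
e^{3r}(1-t)^rP_1\in(1-t)^mE+s^rE.
\end{equation}

Let $p$ be a prime dividing $e$, and put $G=\ZZ_p[[1-t]]/(s^r)$. Modulo $p$, the element $s$ is a unit times a power of $1-t$ with exponent less than $e$. By Weierstrass preparation, $G$ is a free $\ZZ_p$-module of finite rank, and $(1-t)^{er}\in pG$. Since $s\equiv e$ modulo $1-t$, the element $1-t$ divides $e^r$ in $G$, so it is not a zero divisor.

Now~\eqref{eq:deep} and the inequality $m-r\ge4e^2r^2$ give
\[
e^{3r}P_1\in(1-t)^{m-r}G\subseteq p^{4er}G\subseteq e^{4r}G.
\]
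Thus $P_1\in e^rG$. Setting $t=1$ maps $G$ onto $\ZZ_p/(e^r)$, so $P_1(1)\in e^r\ZZ_p$. This holds for every prime $p$ dividing $e$, and the lemma follows.
\end{proof}

\section{Construction of the division ring}\label{sec:division}

\begin{proof}[Proof of Theorem~\ref{thm:domain}]
Let $M$ be a finitely generated right $D\otimes A$-module, graded by total degree, with Hilbert series $h(t)$. We attach to it a module over $D\otimes C$.

First put $\widetilde M=\bigoplus_{\gamma\in\Gamma}M_{|\gamma|}$. Let an element of $D\otimes A$ of degree $\gamma'$ act as it does on $M$, sending the summand indexed by $\gamma$ to the one indexed by $\gamma+\gamma'$. This is a $\Gamma$-graded module, generated by $e^{m-1}$ copies of each generator of $M$. Next undo the twist by setting
\[
\xi\cdot b=\xi*\theta^{-\gamma}(b)\qquad\text{for }\xi\in\widetilde M_\gamma\text{ and }b\in D\otimes C.
\]
For $b$ of degree $\gamma'$, we have
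\[
(\xi\cdot b)\cdot b'=\xi*\big(\theta^{-\gamma}(b)*\theta^{-\gamma-\gamma'}(b')\big)=\xi\cdot(bb').
\]
So $\widetilde M$ is a finitely generated $\Gamma$-graded $D\otimes C$-module.

Its Hilbert function depends only on the total degree, and so $K(\widetilde M)=\Delta(P)$, where $P=(1-t)^Nh(t)$. In particular, $P$ is a Laurent polynomial. Proposition~\ref{prop:K} and Lemma~\ref{lem:arith} show that
\[
\kappa(M):=\lim_{t\to1^-}\frac{(1-t)^Nh(t)}{(1-t^e)^r}
\]
is an integer. The function $\kappa$ is additive on short exact sequences. Since $C$ is a complete intersection of $r$ forms of degree $e$, we have $\kappa(D\otimes A)=1$.

We claim that $\kappa(M)>0$ for every nonzero graded right ideal $M$. In this case $\widetilde M$ is a nonzero submodule of $\widetilde{D\otimes A}$, which is a free $D\otimes C$-module. The ring $C$ is free over a polynomial subring on $N-r$ linear forms. So $\widetilde M$ contains a shifted copy of a polynomial ring over $D$ in $N-r$ variables. Hence $e^{m-1}h(t)\ge t^d/(1-t)^{N-r}$ coefficientwise for some $d$, which proves the claim.

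Let $a\in D\otimes A$ be nonzero and homogeneous for the total degree, and let $M$ be its right annihilator. Then
\[
\kappa(a(D\otimes A))+\kappa(M)=1.
\]
The first term is a positive integer, so the claim forces $M=0$. A $\ZZ$-graded ring without homogeneous zero divisors is a domain.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:division}]
Put $D_0=\Bbbk$. Given a division algebra $D_{a-1}$, the ring $D_{a-1}\otimes A$ is a noetherian domain, by Proposition~\ref{prop:A} and Theorem~\ref{thm:domain}. Let $D_a$ be its division ring of fractions. Let $X_a$ and $\lambda_{ab}$ be the elements $X$ and $\lambda_b$ from this copy of $A$, and put $D=D_n$.

Distinct copies of $A$ commute, so the $X_a$ commute. Central elements stay central at each stage. Since $A^{\otimes n}$ embeds in $D$, the $\lambda_{ab}$ are algebraically independent. The required equations are those of Proposition~\ref{prop:A}.
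\end{proof}

\section{Construction of lex-plus-powers ideals}\label{sec:lpp}

We use the following result, which holds over every field.

\begin{thm}[\cite{CL,MM}]\label{thm:powers}
Let $J\subseteq S$ be a homogeneous ideal containing $x_1^{e_1},\dots,x_c^{e_c}$. There is a lex-plus-powers ideal $L$ with the Hilbert function of $J$, and $\beta_{i,j}(S/J)\le\beta_{i,j}(S/L)$ for all $i,j$.
\end{thm}

Extending $\Bbbk$ changes neither Hilbert functions nor Betti numbers, so we may assume that $\Bbbk$ is algebraically closed.

\begin{construction}\label{con:J}
Let $I\supseteq(f_1,\dots,f_c)$ be homogeneous, and put $e=e_c$. Multiply each $f_b$ by a power of a general linear form, and adjoin $e$th powers of general linear forms. This gives a regular sequence $F_1,\dots,F_n$ of forms of degree $e$, in which $f_b$ divides $F_b$ for $b\le c$. Apply Theorem~\ref{thm:division}.

Let $K=\Bbbk(\lambda_{ab})$. The forms $X_a^e$ generate the ideal $(F_1,\dots,F_n)$ of $K\otimes S$, so they are a regular sequence. Lemma~\ref{lem:transport} applies to $B=D\otimes S$, with $X_a$ acting by left multiplication. It identifies $B$ with $D[y]$ as a right $D[y]$-module, by $X^\alpha d\mapsto y^\alpha d$.

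A form $g\in S$ acts $D[y]$-linearly on $B$, hence as left multiplication by some $\tilde g\in D[y]$. The map $g\mapsto\tilde g$ is a graded ring homomorphism. The submodule $IB$ becomes a right ideal $J\subseteq D[y]$, which has the same Hilbert function and Betti diagram as $I$. Moreover,
\begin{equation}\label{eq:F}
\tilde F_b=\sum_a\mu_{ba}y_a^e,
\end{equation}
where $(\mu_{ba})$ is the inverse of $(\lambda_{ab})$. The $\mu_{ba}$ are algebraically independent, so all minors of this matrix are nonzero. Gaussian elimination on $\tilde F_1,\dots,\tilde F_c\in J$ therefore gives elements
\begin{equation}\label{eq:elim}
y_a^e+\sum_{b>c}\mu'_{ab}y_b^e\in J\qquad\text{for }a=1,\dots,c.
\end{equation}
\end{construction}

\begin{proof}[Proof of Theorem~\ref{thm:lpp}]
Use the lexicographic order with $y_1>\dots>y_n$. The leading monomials of $J$ span a monomial ideal $J'\subseteq\Bbbk[y]$ with the same Hilbert function. By~\eqref{eq:elim}, it contains $y_2^e,\dots,y_c^e$. By~\eqref{eq:F}, the form $\tilde F_1$ stays nonzero when $y_2,\dots,y_n$ are set to zero. The same is then true of its factor $\tilde f_1$, so $y_1^{e_1}\in J'$.

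The monomial order filters the Koszul complex of $y_1,\dots,y_n$ on $J$, and the associated graded complex is the Koszul complex on $D\otimes J'$. In each degree these are finite complexes of finite-dimensional $D$-vector spaces. Hence
\[
\beta_{i,j}(S/I)=\beta_{i,j}(D[y]/J)\le\beta_{i,j}(\Bbbk[y]/J').
\]
Now apply Theorem~\ref{thm:powers} to $J'$.
\end{proof}

For Theorem~\ref{thm:egh}, we treat the first two variables separately.

\begin{lemma}\label{lem:two}
Let $M\subseteq D[y_1,y_2]$ be a graded right ideal. Suppose that it contains nonzero forms of degrees $e_1\le e_2$ that generate a right ideal of finite colength. Then $M$ has the Hilbert function of a monomial ideal $L(M)\subseteq\Bbbk[y_1,y_2]$ containing $y_1^{e_1}$ and $y_2^{e_2}$. These ideals can be chosen so that $M\subseteq M'$ implies $L(M)\subseteq L(M')$.
\end{lemma}

\begin{proof}
Let $h$ be the Hilbert function of $D[y_1,y_2]/M$. We claim that
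\begin{enumerate}
\item[(a)] $h(d+1)\le h(d)$ if $M_d\ne0$, and
\item[(b)] $h(d+1)\le\max\{h(d)-1,0\}$ if $d\ge e_2-1$.
\end{enumerate}
Part (a) follows by comparing leading monomials.

For (b), suppose that $h(d+1)\ge h(d)$. Let $M^\circ$ be generated by the elements of $M$ of degree at most $d+1$. For $j\ge d+1$, we have $M^\circ_{j+1}=M^\circ_jy_1+M^\circ_jy_2$, and the two summands both contain $M^\circ_{j-1}y_1y_2$. Hence
\[
\dim M^\circ_{j+1}-\dim M^\circ_j\le\dim M^\circ_j-\dim M^\circ_{j-1}.
\]
For $j=d+1$ the right side is at most one. So $M^\circ$ has codimension at least $h(d+1)$ in every later degree. But $M^\circ$ contains the two given forms, and therefore $h(d+1)=0$.

Put $i_d=\max\{0,d-e_2+1\}$, and consider the monomials
\[
y_1^iy_2^{d-i}\qquad\text{with }i_d\le i<i_d+h(d).
\]
If $M_d=0$, these are all the monomials of degree $d$. If $M_d\ne0$ and $h(d+1)>0$, then (a) and (b) give $i_{d+1}+h(d+1)\le i_d+h(d)$. So this set of monomials is closed under taking divisors.

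The set omits $y_2^{e_2}$, since $i_{e_2}=1$. It omits $y_1^{e_1}$ because $i_{e_1}+h(e_1)\le e_1$. This last inequality follows from $M_{e_1}\ne0$ when $e_1<e_2$, and from (b) when $e_1=e_2$. Let $L(M)$ be spanned by the remaining monomials. It grows when $h$ decreases.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:egh}]
By Theorem~\ref{thm:lpp}, we may assume that $c\ge3$. Write elements of $D[y]$ as $\sum_\alpha w_\alpha y^\alpha$, where $w_\alpha\in D[y_1,y_2]$ and $y^\alpha$ is a monomial in $y_3,\dots,y_n$. List these monomials by increasing degree, and within each degree in decreasing lexicographic order.

Let $J_\alpha$ be spanned by the coefficients $w_\alpha$ of the forms in $J$ in which no earlier monomial occurs. This is a graded right ideal of $D[y_1,y_2]$. We have $J_\alpha\subseteq J_{\alpha'}$ whenever $y^\alpha$ divides $y^{\alpha'}$, and $\bigoplus_\alpha J_\alpha y^\alpha$ has the Hilbert function of $J$. By~\eqref{eq:elim}, $J_\alpha$ is the unit ideal when $y^\alpha=y_a^e$ with $3\le a\le c$.

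The ideal $J_0$ contains the images of $\tilde f_1$ and $\tilde f_2$ modulo $y_3,\dots,y_n$. By~\eqref{eq:F}, these images are nonzero, and they generate a right ideal containing $y_1^e$ and $y_2^e$. So Lemma~\ref{lem:two} applies to every $J_\alpha$. It follows that $\bigoplus_\alpha L(J_\alpha)y^\alpha$ is a monomial ideal that contains $y_1^{e_1},\dots,y_c^{e_c}$ and has the Hilbert function of $I$. Theorem~\ref{thm:powers} completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cb}]
Take $n=c+1$. Let $f_1,\dots,f_c$ define $\Omega$, and let $g\notin(f_1,\dots,f_c)$ define the hypersurface. By Theorem~\ref{thm:lpp}, the ideal $(f_1,\dots,f_c,g)$ has the Hilbert function of a monomial ideal $L\supseteq(x_1^e,\dots,x_c^e)$. Comparing dimensions in degree $d$, we see that $L$ contains a monomial $x^\alpha$ of degree $d$ with $\alpha_1,\dots,\alpha_c<e$.

In each large degree, exactly $e^c$ monomials lie outside $(x_1^e,\dots,x_c^e)$, and $\prod_{i\le c}(e-\alpha_i)$ of them are multiples of $x^\alpha$. This gives the stated bound on the Hilbert polynomial of $S/L$.
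\end{proof}

\section{Remarks on other degrees}\label{sec:remarks}

Theorem~\ref{thm:cone} has no restriction on the degrees, whereas Theorem~\ref{thm:lpp} does. We close with one comment on each.

\begin{example}
All hypersurfaces of degree $e$ in $n$ variables have the same cone of Betti diagrams and the same relation $\preceq$. For $n=e=2$, the cone is computed in~\cite{BBEG}, and its order is discussed in~\cite[\S8]{BEKS}. In general, Theorem~\ref{thm:cone} reduces both questions to the single ring $S/(x_1^e)$.
\end{example}

\begin{remark}
The absence of common zeros is necessary in Theorem~\ref{thm:division}. Suppose that $X\in D\otimes S_1$ and $X^e\in D\otimes\fa$, where the forms in $\fa\subseteq S_e$ vanish at a point $\xi$. Then $X(\xi)$ is nilpotent, and hence zero.

When the degrees $e_i$ differ, the forms of low degree in $(f_1,\dots,f_c)$ do have common zeros. Section~\ref{sec:lpp} avoids this obstacle for the smallest degree in the case of Betti numbers, and for the two smallest degrees in the case of Hilbert functions. The remaining degree sequences in positive characteristic are not covered by our argument.
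\end{remark}

\begin{thebibliography}{EGH96}

\bibitem[Ab]{Ab} A.~Abedelfatah, \emph{On the Eisenbud--Green--Harris conjecture}, Proc. Amer. Math. Soc. \textbf{143} (2015).

\bibitem[ATV]{ATV} M.~Artin, J.~Tate, and M.~Van den Bergh, \emph{Modules over regular algebras of dimension 3}, Invent. Math. \textbf{106} (1991).

\bibitem[BH]{BH} J.~Backelin and J.~Herzog, \emph{On Ulrich-modules over hypersurface rings}, Commutative Algebra (Berkeley, 1987), MSRI Publ. 15, Springer, 1989.

\bibitem[BBEG]{BBEG} C.~Berkesch, J.~Burke, D.~Erman, and C.~Gibbons, \emph{The cone of Betti diagrams over a hypersurface ring of low embedding dimension}, J. Pure Appl. Algebra \textbf{216} (2012).

\bibitem[BEKS]{BEKS} C.~Berkesch, D.~Erman, M.~Kummini, and S.~V Sam, \emph{Poset structures in Boij--S\"oderberg theory}, arXiv:1010.2663.

\bibitem[CM]{CM} G.~Caviglia and D.~Maclagan, \emph{Some cases of the Eisenbud--Green--Harris conjecture}, Math. Res. Lett. \textbf{15} (2008).

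\bibitem[CS]{CS} G.~Caviglia and A.~Sammartano, \emph{On the lex-plus-powers conjecture}, Adv. Math. \textbf{340} (2018).

\bibitem[CL]{CL} G.~F.~Clements and B.~Lindstr\"om, \emph{A generalization of a combinatorial theorem of Macaulay}, J. Combin. Theory \textbf{7} (1969).

\bibitem[EGH93]{EGH93} D.~Eisenbud, M.~Green, and J.~Harris, \emph{Higher Castelnuovo theory}, Ast\'erisque \textbf{218} (1993).

\bibitem[EGH96]{EGH96} D.~Eisenbud, M.~Green, and J.~Harris, \emph{Cayley--Bacharach theorems and conjectures}, Bull. Amer. Math. Soc. \textbf{33} (1996).

\bibitem[ES09]{ES09} D.~Eisenbud and F.-O.~Schreyer, \emph{Betti numbers of graded modules and cohomology of vector bundles}, J. Amer. Math. Soc. \textbf{22} (2009).

\bibitem[ES11]{ES11} D.~Eisenbud and F.-O.~Schreyer, \emph{Boij--S\"oderberg theory}, Combinatorial Aspects of Commutative Algebra and Algebraic Geometry, Abel Symp. 6, Springer, 2011.

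\bibitem[FR]{FR} C.~Francisco and B.~Richert, \emph{Lex-plus-powers ideals}, Syzygies and Hilbert Functions, Chapman \& Hall/CRC, 2007.

\bibitem[GH]{GH} S.~G\"unt\"urk\"un and M.~Hochster, \emph{The Eisenbud--Green--Harris conjecture for defect two quadratic ideals}, Math. Res. Lett. \textbf{27} (2020).

\bibitem[HUB]{HUB} J.~Herzog, B.~Ulrich, and J.~Backelin, \emph{Linear maximal Cohen--Macaulay modules over strict complete intersections}, J. Pure Appl. Algebra \textbf{71} (1991).

\bibitem[MM]{MM} J.~Mermin and S.~Murai, \emph{The lex-plus-powers conjecture holds for pure powers}, Adv. Math. \textbf{226} (2011).

\bibitem[OAI]{OAI} OpenAI, preprints on the Eisenbud--Green--Harris and lex-plus-powers conjectures in characteristic zero, 2026. Cited from memory; bibliographic details not verified.

\bibitem[Zh]{Zh} J.~J.~Zhang, \emph{Twisted graded algebras and equivalences of graded categories}, Proc. London Math. Soc. \textbf{72} (1996).

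\end{thebibliography}

\end{document}
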